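\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title{Creep law of a fracture line in a disordered plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The thermally activated motion of a crack front is studied in the standard
model, a line with long-range elasticity driven through a plane of random
toughness. We prove that the velocity-force relation is exponential: at small
force $f$ and temperature $T$, the quantity $T\ln(1/v)$ equals $1/f$ up to
powers of $\ln(1/f)$. The creep exponent is therefore exactly $\mu=1$, and
there is no zero-velocity phase. Nothing is assumed about roughness, barriers
or quasi-equilibrium. The upper bound on $v$ comes from a construction of
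metastable states, and the lower bound from the rate of dissipation. We discuss
the relation to paper peeling and to the scaling theory of creep.
\end{abstract}

\maketitle

A crack can grow under a load that is too small to break the sample at once.
Heterogeneities hold its front in place, and thermal noise releases one piece
of it at a time. The resulting velocity is tiny and very sensitive to the load.

The simplest setting is a front confined to a plane. It is described by a
height $h_x(t)$ subject to a driving force $f$, a random local toughness, and
an elastic force whose kernel scales as $|k|^\alpha$ in Fourier space, with
$\alpha=1$ \cite{rice}. Without noise such a line is pinned below a depinning
threshold. At temperature $T>0$ and small $f$, scaling theory \cite{creep}
predicts
\begin{equation}
v\sim\exp\left(-\frac{C}{Tf^{\mu}}\right),\qquad
\mu=\frac{1-\alpha+2\zeta}{\alpha-\zeta},
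\label{creep}
\end{equation}
where $\zeta$ is the equilibrium roughness exponent. Koivisto, Rosti and Alava
\cite{kra} measured $\mu=1.0\pm0.1$ in paper peeling. Of three possible
readings they favored $\alpha=1$, $\zeta=1/3$. Later experiments on paper and
on rock were also interpreted with Eq.~(\ref{creep}) \cite{later}.

The formula rests on two hypotheses. One is that barriers scale like
equilibrium energy fluctuations. The other is that typical barriers, not rare
ones, set the velocity \cite{review}. They are supported by a one-loop
renormalization group calculation \cite{chauve}, by studies of barriers and
transition paths \cite{paths}, and by a reduced model \cite{agoritsas}. Recent
simulations take the barrier scaling as an input \cite{russo}. Both hypotheses
have also been disputed: Monthus and Garel argued, for a directed polymer, that
rare traps make $v$ vanish at small $f$ \cite{monthus}. The closest rigorous
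results concern pinning and depinning without thermal activation \cite{pin},
and the ground states of surfaces with local elasticity \cite{dep}. We know of
no proof of a creep law for an elastic line.

Here we give one for the fracture line. We bound the velocity from both sides,
directly from the equation of motion, and the two bounds have the same exponent
$\mu=1$.

The model is the Langevin equation
\begin{equation}
\partial_t h_x=-(Ah)_x+f-\eta_x(h_x)+\sqrt{2T}\,\xi_x(t),\qquad
(Ah)_x=\sum_{y\ne x}\frac{h_x-h_y}{(x-y)^2},
\label{eom}
\end{equation}
with $x\in\Z$, $h_x\in\mathbb R$ and $h(0)=0$. The $\xi_x$ are independent
white noises in time, and $f$ is the load in excess of the mean toughness. The
toughness fluctuation is $\eta_x(u)=\sigma\int\chi(u-u')\,dw_x(u')$. Here
$\sigma>0$, the $w_x$ are independent two-sided Brownian motions, and $\chi$ is
a smooth probability density supported in $[-1,1]$. The potential
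$V_x(u)=\int_0^u\eta_x$ is thus of random-field type. All fields are periodic
in $x$ with period $N$. We take the long-line limit first and define
\[
v_-=\liminf_{t\to\infty}\liminf_{N\to\infty}\frac{\E h_0(t)}{t},\qquad
v_+=\limsup_{t\to\infty}\limsup_{N\to\infty}\frac{\E h_0(t)}{t},
\]
where $\E$ averages over the medium and the noise. Our main result is the
following.

\stmt{Theorem} {\em Put $\ell=\ln(1/f)$. There are positive constants $C,p,f_0$,
depending only on $\sigma$ and $\chi$, such that for all $0<f\le f_0$ and
$0<T\le1$,}
\begin{equation}
\exp\left(-\frac{C\ell^{4}}{Tf}\right)\le v_-\le v_+\le
\exp\left(-\frac{1}{\ell^{p}\,Tf}\right).
\label{main}
\end{equation}

It follows that $\ln[T\ln(1/v_\pm)]/\ln(1/f)\to1$ as $f\to0$, uniformly in $T$.
This gives both the exponent and the Arrhenius form of Eq.~(\ref{creep}), up to
logarithms. The lower bound excludes the scenario of Ref.~\cite{monthus} for
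this model. The scales behind both bounds are those of the reading favored in
Ref.~\cite{kra}. Up to logarithms, a segment of length $L=f^{-3/2}$ moves by
$L^{1/3}$ across a barrier $L^{2/3}$.

The proof starts with the statics of a segment. Below, $c$ and $C$ are positive
constants independent of $f,T,N,t$, and $f$ is small. Let $B_r=\{|x|\le r\}$.
For an interval $I$ of $n$ sites, let $A_I$ be $A$ with zero exterior values,
and put $G=A_I^{-1}$, $\kappa=A_I1$ and $\|\phi\|_A^2=\phi\cdot A_I\phi$.
Exterior heights exert the force $b_x=\sum_{y\notin I}h_y/(x-y)^2$, and $Gb$ is
their harmonic extension. For any force $b$ the Gibbs measure is
\[
\nu^b(dh)\propto\exp\Big\{-\frac1T\Big[\tfrac12\|h\|_A^2-b\cdot h
+\sum_{x\in I}V_x(h_x)\Big]\Big\}\,dh .
\]
We say ``weight'' for a Gibbs probability, and ``probability'' when the medium
is random. The {\em tube} of radius $S$ about $g$ is $\{\|h-g\|_\infty\le S\}$.

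The operator $-A$ generates a random walk, and the symbol of $A$ is
$\pi|k|-k^2/2$ for $|k|\le\pi$. Also $\kappa\ge c/n$. Hence $P_t=e^{-tA_I}$
obeys
\begin{equation}
0\le P_t(x,y)\le C/t,\qquad P_t1\le e^{-ct/n},\qquad G1\le Cn .
\label{heat}
\end{equation}
For $I=B_r$ we have $G1\ge cr$ on $B_{r/2}$, by comparison with a smooth bump,
for which $|A\phi|\le C/r$. These bounds, and Lemmas 1 and 2, also hold for the
periodized kernel when $N\ge n^2$.

We use three standard facts. First, Eq.~(\ref{eom}) preserves the order of
initial data, exterior data and forces \cite{middleton}. Second, for any
potentials $V_x$, the measure $\nu^b$ increases stochastically with $b$, also
when restricted to a cube, and \cite{karlin}
\begin{equation}
\nu^b(E)\,\nu^{b'}(E')\le\nu^{b'}(E\vee E')\qquad(b\le b'),
\label{four}
\end{equation}
where $E\vee E'$ is the set of pointwise maxima. Third, translating each column
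of the medium by a deterministic amount preserves its law (tilt symmetry). In
particular, statements about $h$ under $\nu^0$ apply to $h-Gb$ under $\nu^b$.

The next two lemmas adapt the shift-and-concentration method of Dembin, Elboim,
Hadas and Peled \cite{dep} to $T>0$ and long-range elasticity.

\stmt{Lemma 1} {\em Fix $u>0$, a vector $\phi$, and a bounded set $E$ on which
$\sum_{x:\phi_x\ne0}(|h_x|+|\phi_x|)\le\Delta$. Except with probability
$2e^{-cu^2/\Delta}$,}
\[
\nu^0(E)\le\nu^0(E-\phi)\,
\exp\Big\{\frac1T\Big[u+\tfrac12\|\phi\|_A^2-\inf_{h\in E}h\cdot A_I\phi\Big]\Big\}.
\]

{\em Proof.} Let $\Psi(E)$ be $T$ times the logarithm of the partition function
of $E$. Condition on the columns where $\phi_x=0$, and denote the conditional
mean by $\E'$. Substituting $h\to h-\phi$ and using tilt symmetry gives
$\E'\Psi(E)\le\E'\Psi(E-\phi)+\frac12\|\phi\|_A^2-\inf_Eh\cdot A_I\phi$.
Since ${\rm Var}\,V_x(s)\le\sigma^2|s|$, both $\Psi(E)$ and $\Psi(E-\phi)$ are
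$\sigma\sqrt\Delta$-Lipschitz functions of the remaining white noises. Gaussian
concentration finishes the proof. $\square$

\stmt{Lemma 2} {\em If $n\ge C$ and $S^3\ge Cn$, then except with probability
$e^{-cS^3/n}$,}
\[
\nu^0(\|h\|_\infty>S)\le\exp[-cS^2/(T\ln^2n)] .
\]

{\em Proof.} It suffices to bound the shell
$\Sigma=\{S/2<\|h\|_\infty\le S\}$ and then sum over $2S,4S,\dots$. Let $t$ run
over dyadic values from a small constant $t_0$ to $t_1\le Cn$. They are chosen
so that $h-P_{2t_0}h$ and $P_{4t_1}h$ are at most $S/8$ in modulus on $\Sigma$.
Put $\epsilon=(t/n)^{1/3}$ and $\delta_t=c_0(\epsilon^{1/4}+1/\ln n)$, so that
$\sum_t\delta_t\le Cc_0$.

For $y\in I$ let $\psi(x)=\int_t^{3t}P_s(x,y)\,ds$. Then
$h\cdot A_I\psi=[(P_t-P_{3t})h]_y$, and $0\le\psi\le C$, $\|\psi\|_1\le2t$,
$\|A_I\psi\|_1\le2$. Split $\psi$ into $\psi_1=(\psi-\epsilon)^+$ and
$\psi_2=\min(\psi,\epsilon)$. These are bounded by $e_1=C$ and $e_2=\epsilon$.
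Their supports have at most $n_1=2t/\epsilon$ and $n_2=n$ sites, so
$e_j^2n_j\le C\epsilon^2n$. Each $\psi_j$ is a monotone contraction of $\psi$,
so $\|\psi_j\|_A^2\le\psi_j\cdot A_I\psi\le2e_j$.

Apply Lemma 1 to $\Sigma\cap\{\pm h\cdot A_I\psi_j\ge\delta_tS\}$ with
$\phi=\pm\delta_tS\psi_j/(2e_j)$ and $u=\delta_t^2S^2/(8e_j)$. Each of these four
sets has weight at most $e^{-c\delta_t^2S^2/T}$, except with probability
$Ce^{-cS^3/(n\epsilon)}$. In the exceptional case call $y$ bad. By Markov's
inequality there are at most $t\delta_t$ bad sites for every $t$, except with
probability $\sum_tC\epsilon^{-4}e^{-cS^3/(n\epsilon)}\le e^{-c'S^3/n}$.

Remove from $\Sigma$ the $O(n\ln n)$ sets that belong to good sites. On the
remainder, Eq.~(\ref{heat}) gives
\[
|(P_{2t}-P_{4t})h|=|P_t(P_t-P_{3t})h|\le2\delta_tS+(C/t)\,t\delta_t\,2S .
\]
Summing over $t$ gives $\|h\|_\infty\le S/2$ if $c_0$ is small. So the
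remainder is empty. $\square$

\medskip
We now turn to the upper bound on the velocity. The idea is to find levels that
a piece of the line almost never occupies in equilibrium. An energy step placed
at such a level changes the Gibbs measure but is not felt by the dynamics for a
long time. A staircase of these steps will hold the line against the load.

With constants $q$ and $C_*$ to be fixed, put
\[
K=\lceil\ell^q\rceil,\quad L=\lfloor(fK)^{-3/2}\rfloor,\quad
S^3=C_*L\ln\ell,\quad\Theta=\frac{S^2}{\ell^4},\quad
M^2=\frac{K\Theta}{\ell^3},\quad M'=\ell^3M .
\]
Choose $R$ so that $B_{R/2}$ consists of $2K+1$ blocks of $2L+1$ sites. Let
$\bar h_i$ be the mean height in block $i$, and let $\nu$ be $\nu^0$ in $B_R$.
A {\em penalty} is a function $U=\sum_iU_i(\bar h_i)$ with
$0\le U_i\le\Theta$, and $\nu_U\propto e^{-U/T}\nu$. A level $a\in[-M',M']$ is a
{\em gate} of block $i$ if, for every penalty,
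\begin{equation}
\nu_U(\mathcal W)\le e^{-\Theta/T},\qquad
\mathcal W=\{|\bar h_i-a|\le1,\ \|h\|_\infty\le M'\}.
\label{gate}
\end{equation}

\stmt{Lemma 3} {\em There are $C_*$ and $q_0$, independent of $q$, such that a
given interval of length $S\ell^{q_0}$ in $[-M',M']$ contains a gate of a given
block with probability at least $1-2\ell^{-7}$.}

{\em Proof.} We first plant a hill at level $a$ and show that it makes a gate.
Center the block at the origin and measure heights from $a$. In the columns of
$B_L$, add to $V_x(u)$ a trapezoid smoothed with $\chi$. It is nonnegative,
equals $\Lambda S^2/L$ for $|u|\le S$, vanishes for $|u|\ge2S$, and has slope
at most $C\Lambda S/L$. The constant $\Lambda$ is chosen below. In steps (i)
and (ii), $\nu_U$ includes the hill.

(i) {\em The line is unlikely to cross the hill steeply.} We use a Campanato
iteration \cite{giaquinta}. For $r=L,2L,4L,\dots$ put $s_r=S\sqrt{r/L}$. Let
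$\Omega_r$ be the event that $\max_{B_{r'}}|h|\le25s_{r'}$ for all such
$r'\ge r$. Let $D$ be a large power of two. Since $M'^2=KS^2/\ell$, we have
$\mathcal W\subset\Omega_r$ for $r>R/(2D)$. For smaller $r$ put $\rho=Dr$ and
$H=36s_\rho$, and condition on the exterior of $B_\rho$. On $\Omega_{2r}$ this
exterior is {\em admissible}, meaning $|h_y|\le H\sqrt{|y|/\rho}$. Its force
obeys $|b|\le CH\kappa$, so its harmonic extension $g$ obeys $|g|\le CH$ in
$B_\rho$.

For $z_0\in\frac12\Z$ with $|z_0|\le r$, compare $g(z_0+z)-g(z_0-z)$ with
$\omega(z)=CH\,{\rm sgn}(z)(|z|/\rho)^{3/4}$. Concavity and subadditivity give
$\omega(z+s)+\omega(z-s)\le2\omega(z)$ for $z>0$, so $A\omega\ge0$ there. Odd
functions obey the maximum principle on $z>0$, because
$(z-y)^{-2}\ge(z+y)^{-2}$ for $y>0$. Thus $\omega$ dominates for $z>0$, as it
does for $z>\rho/2$. The oscillation of $g$ on $B_r$ is therefore at most
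$CHD^{-3/4}$. We fix $D$ so that this is at most $s_r/2$.

Next we reduce to finitely many exteriors. Let $\kappa^\epsilon$ be the part of
$\kappa$ due to the layer $\rho<|y|\le(1+\epsilon)\rho$. The force from beyond
this layer, in units of $H/\rho$, is a bounded Lipschitz function of $x/\rho$,
with constants that depend only on $\epsilon$. The admissible exteriors thus
fall into $C(\epsilon)$ deterministic classes. In each class the force differs
from that of a representative, $b$, by at most
$\beta=4H\kappa^\epsilon+\epsilon H/\rho$. Now $G\kappa^\epsilon$ is the
probability that the walk leaves $B_\rho$ by landing in the layer. The rescaled
walk converges to the Cauchy process, whose exit distribution from an interval
has a density \cite{bgr}. We can therefore fix $\epsilon$ so that
$G\beta\le s_r/2$ on $B_r$ for large $L$.

Let $g_0=(Gb)_0$, and choose $j\in\{0,10\}$ with $|g_0+js_r|\ge5s_r$. The force
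$b'=b+\beta+js_r\kappa$ dominates the whole class. The tube of radius $s_r$
about $Gb'$ misses the hill, and on $B_r$ it lies below $g_0+12s_r$. Lemma 2
applies to this tube, and the hill can only increase its weight. The same
argument works from below. Hence, except with probability
$C\exp(-c\sqrt{r/L}\,S^3/L)$, every admissible exterior gives weight at most
$2e^{-cs_r^2/(\ell^2T)}$ to an oscillation on $B_r$ larger than $24s_r$.

A penalty changes conditional weights by at most the factor
$e^{C\Theta\rho/(LT)}\le e^{Cs_r^2/(\ell^4T)}$. On $\mathcal W$, an oscillation
of at most $24s_r$ implies $\max_{B_r}|h|\le25s_r$. Summing over $r$, we find
that except with probability $Ce^{-cS^3/L}$,
\begin{equation}
\nu_U(\mathcal W\setminus\Omega_L)\le e^{-cS^2/(\ell^2T)}
\quad\text{for all penalties.}
\label{steep}
\end{equation}

(ii) {\em The line is unlikely to cross the hill gently.} Condition on the
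exterior of $B_{2L}$. On $\Omega_L$ its force satisfies $b\le C_1S\kappa$. Let
$\nu^+$ be the measure in $B_{2L}$ with force $C_1S\kappa$ and no hill. Choose
$\phi=CS\,G1/L$ with $\phi\ge(C_1+26)S$ on $B_L$, and let $E'$ be the tube of
radius $S$ about $C_1S-\phi$. By Lemma 2 the tube $E'+\phi$ has weight at least
$1/2$. Since $\|\phi\|_A^2\le CS^2$ and $\|A_I\phi\|_1\le CS$, Lemma 1 with
$u=S^2$ then gives $\nu^+(E')\ge e^{-C_2S^2/T}$, except with probability
$Ce^{-cS^3/L}$.

On $\mathcal W\cap\Omega_L$ the configuration lies in
\[
E=\{|\bar h_i|\le1,\ \max_{B_L}|h|\le25S,\ \max_{B_{2L}}|h|\le CS\}.
\]
For $C$ large, $E\vee E'\subset E$. Also $E'$ misses the hill. Applying
Eq.~(\ref{four}) with the hill present, the weight of $E$ for any
$b\le C_1S\kappa$ is at most
\begin{equation}
e^{C_2S^2/T}\int_Ee^{-(\text{hill energy})/T}\,d\nu^+ .
\label{hill}
\end{equation}

Put $\psi=h-C_1S$, and let $\Pi_m$ project on the lowest $m$ modes of
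$A_{B_{2L}}$. Let $m=m_0,2m_0,\dots$, up to the first value with $\Pi_m=1$. Put
$e_m^2=\Gamma S^2\sqrt{m/m_0}$ with $\Gamma=8(C_2+1)$. Consider the part of $E$
where $\|\Pi_m\psi\|_A>e_m$. Among the vectors $e_m\Pi_m\psi/\|\Pi_m\psi\|_A$
that occur there, take a maximal $e_m/2$-separated set. It has at most $5^m$
elements $\phi$, each with $\|\phi\|_2\le CS\sqrt L$. Every $\psi$ in this part
satisfies $\psi\cdot A_I\phi\ge7e_m^2/8$ for one of them.

By Lemma 1 with $u=e_m^2/8$, this part has weight at most $5^me^{-e_m^2/4T}$,
except with probability $2\cdot5^m\exp[-c(m/m_0)S^3/L]$. We have $m\le CL$, so
$m\ll e_m^2$, and $S^3/L\to\infty$. Thus these parts have total weight at most
$e^{-\Gamma S^2/8T}$, except with probability $Ce^{-cS^3/L}$.

The $(m+1)$st eigenvalue of $A_{B_{2L}}$ is at least $cm/L$. Indeed, a vector
with zero mean on each of $m$ nearly equal subintervals has
$\|\phi\|_2^2\le C(L/m)\|\phi\|_A^2$. On the rest of $E$ we may therefore write
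$\psi=\varphi+\varphi'$, with $\|\varphi\|_A^2\le\Gamma S^2$ and
$\|\varphi'\|_2^2\le C\Gamma S^2L/m_0$.

View $h$ as a step function. By sliding a half-length window, we find nested
real intervals $J_0\supset J_1\supset\dots\supset J_{k_0}$, where $J_0$ is the
block, each is half as long as the last, and $h$ has mean $\bar h_i$ on all of
them. For two distinct sites that meet $J_0$, the sum of $|J_k|^{-2}$ over the
intervals that meet both is at most $C(x-y)^{-2}$. Hence
\[
\sum_k{\rm Var}_{J_k}\varphi=\sum_k\frac1{2|J_k|^2}\iint_{J_k^2}
(\varphi_x-\varphi_y)^2\le C\Gamma S^2 .
\]
Fix $k_0$ so that some term is at most $S^2/32$. Then fix $m_0$ so that
$\|\varphi'\|_2^2/|J_{k_0}|\le S^2/32$. On that interval
${\rm Var}\,h\le S^2/8$, so $|h|\le S$ on at least half of it. The hill energy
is then at least $2^{-k_0}\Lambda S^2$.

With $\Lambda=2^{k_0}(C_2+1)$, expression (\ref{hill}) is at most $2e^{-S^2/T}$.
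A penalty multiplies this by at most $e^{C\Theta/T}$. Together with
Eq.~(\ref{steep}) this proves Eq.~(\ref{gate}) in the planted medium, except
with probability $Ce^{-cS^3/L}$. We fix $C_*$ so that this is at most
$\ell^{-7}$.

(iii) {\em The original medium contains such gates.} The hill is a
Cameron--Martin shift of the white noise, with squared norm at most
$CS^3/L\le C\ln\ell$. Its likelihood ratio thus has mean $1$ and variance at
most $\ell^C$. The given interval holds $c\ell^{q_0}$ disjoint positions for the
hill, and their likelihood ratios are independent. For $q_0$ large, the average
ratio is within $\ell^{-7}$ of $1$ in $L^1$. So planting at a uniformly chosen
position changes the probability of any event by at most $\ell^{-7}$. $\square$

\medskip
We now set $q=2q_0+22$ and $t_*=e^{\Theta/2T}$.

\stmt{Lemma 4} {\em Consider Eq.~(\ref{eom}) in $B_R$ with zero exterior and
without the term $f$. It has a solution $\tilde h$, with a medium-dependent
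random initial state, such that}
\begin{equation}
\tilde h\ge-C_3M\ \text{ on }B_R,\qquad
\tilde h\le-c_3M\ \text{ on }B_{R/4},\qquad 0\le t\le t_*,
\label{trap}
\end{equation}
{\em except with a probability $\delta$ that tends to $0$ with $f$, uniformly
in $T$.}

{\em Proof.} Divide $[-M',M']$ into $\lceil\ell^6\rceil$ equal windows. Each is
longer than $S\ell^{q_0}$. By Lemma 3 and Markov's inequality, with probability
at least $1-2/\ell$ all but a fraction $\ell^{-6}$ of the block-window pairs
contain a gate. Select one gate in each such pair. Let $U_i$ start from $0$ and
jump by $\Theta/\lceil\ell^6\rceil$ at each selected gate. For
$\|h\|_\infty\le M'$,
\[
U={\rm const}+F\sum_{x\in B_{R/2}}h_x+O(K\Theta/\ell^6),\qquad
F=\frac{\Theta}{2M'(2L+1)} .
\]
Since $FR$ is of order $M$, the profile $\phi=FG1_{B_{R/2}}$ lies between $0$
and $CM$, and it exceeds $3c_3M$ on $B_{R/4}$.

We apply Lemma 2 twice, which is allowed because $M^3/R\to\infty$. At zero
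force, $\{\|h\|_\infty>M'\}$ has weight at most $e^{-cK\Theta\ell/T}$, which
outweighs the factor $e^{CK\Theta/T}$ due to $U$. At force $-F1_{B_{R/2}}$, the
complement of the tube of radius $c_3M$ about $-\phi$ has weight at most
$e^{-cK\Theta/(\ell^5T)}$, which outweighs the error in the linear
approximation of $U$. Call $h$ {\em safe} if it lies in this tube and every
$\bar h_i$ is more than $1$ away from the selected gates of its block. By
Eq.~(\ref{gate}), the unsafe set has $\nu_U$-weight at most
$\ell^Ce^{-\Theta/T}$.

Draw $\tilde h(0)$ from $\nu_U$, and kill the process when some $\bar h_i$ hits
a selected gate. On each cell cut out by the gates, $\nu_U$ is a constant
multiple of the invariant measure $\nu$. So the law of the killed process is at
most $\nu_U$ at all times. Inspect the process at multiples of $L^{-2}$. With
probability tending to one, the drift is at most $L$ wherever
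$\|h\|_\infty\le M'$. From a safe state, the chance of moving by $1/2$ before
the next inspection is then at most $CRe^{-cL^2/T}$. The chance of either an
unsafe inspection or such a move before $t_*$ is at most
$Ct_*L^2(\ell^Ce^{-\Theta/T}+Re^{-cL^2/T})$, which tends to $0$. $\square$

\medskip
To pass from one box to the whole line, let $\Phi_y=\epsilon M\sqrt{|y|/R}$
outside $B_R$, and let $A\Phi=f$ inside. Since $fR\le CL^{1/3}\ll M$, we can fix
$\epsilon$ so that $\epsilon M\le\Phi\le c_3M/2$ in $B_R$. Construct $\tilde h$
in the medium translated by $a+\Phi$. Then $a+\Phi+\tilde h$ solves the driven
equation (\ref{eom}) in $B_R$, with exterior $a+\Phi$. On the event (\ref{trap})
it stays below $a$ on $B_{R/4}$.

Let $C_4=C_3+1$, $a\ge C_4M$ and $N>2R+1$. Let $\tau(a)$ be the first time that
$\max_{B_{R/4}}h\ge a$. Let $\tau_1$ be the first time that $h$ touches
$a-C_4M+\Phi$, and $\tau_2$ the first time that it touches $a+\Phi$ outside
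$B_R$. Start $\tilde h$ at time $\tau_1$, driven by the same thermal noise as
$h$. We always have $\tau(a)\ge\tau_1$. On the event (\ref{trap}), order
preservation gives $\tau(a)\ge\min(\tau_1+t_*,\tau_2)$.

This event can be made independent of $\tau_1$. In the columns of $B_R$, the
time $\tau_1$ depends only on the white noise below $a-C_4M+\Phi+1$. In
constructing $\tilde h$, replace that part of the white noise by an independent
copy. On the event (\ref{trap}) the solution never feels the replacement.

Fix $t$ and put $\mathcal L(a)=\E[e^{-\gamma\tau(a)};\tau(a)\le t]$. Cover $\Z$
by translates of $B_{R/4}$, indexed by $j\in\Z$. On the $j$th one,
$\Phi\ge d_j=cM\sqrt{1+|j|}$. Translation invariance gives
\[
\mathcal L(a)\le(\delta+e^{-\gamma t_*})\sum_j\mathcal L(a-C_4M+d_j)
+\sum_j\mathcal L(a+d_j).
\]
Choose a constant $\lambda$ with $\sum_je^{-\lambda d_j/M}\le1/4$. Then take
$\gamma=C/t_*$ and $f$ small, so that
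$(\delta+e^{-\gamma t_*})e^{\lambda C_4}\le1$.

Let $X=\sup_a\mathcal L(a)e^{\lambda a/M}$. We have $|\eta_x(u)|\le Y_x+|u|$,
where $Y_x$ has Gaussian tails. By Gronwall's inequality,
$\max_{s\le t}\|h(s)\|_\infty$ has Gaussian tails at fixed $N$, so $X$ is
finite. The recursion gives $X\le\max(e^{\lambda C_4},X/2)$, so
$X\le e^{\lambda C_4}$. Hence $h_0(t)\ge a$ has probability at most
$Ce^{\gamma t-\lambda a/M}$, and
\begin{equation}
\E\,h_0(t)^+\le CM(1+t/t_*).
\label{upper}
\end{equation}
Since $\Theta\ge c/(f\ell^{q+4})$, this proves the upper bound in
Eq.~(\ref{main}) with $p=q+5$.

\medskip
The lower bound rests on a different idea. A slow line dissipates little, so it
is close to local equilibrium; this use of dissipation goes back to
Ref.~\cite{gpv}. But a long segment in equilibrium under the force $f$ bulges
forward, and the segments of a homogeneous line cannot all do so.

Start the line from independent heights uniform on $[-1,0]$. By order
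preservation this only slows it down. It stays above a flat-started line driven
by any force $-f'<0$. Reflecting Eq.~(\ref{upper}) and letting $f'\to0$ shows
that $\E h_0(t)^-=o(t)$, with $N\to\infty$ taken first. So it suffices to bound
$\E|h_0(t)|$ from below.

Fix $t\ge1$. Let $\bE$ and $\mathbf P$ refer to the medium, a uniform time
$s\in[0,t]$, and $h(s)$. Let $\mathsf p$ be the density of $h(s)$ given the
medium and $s$. Let $\mathcal H=\frac12h\cdot Ah+\sum_x[V_x(h_x)-fh_x]$ be the
energy of one period. The dissipation per site is
$\mathcal D=\bE(\partial_0\mathcal H+T\partial_0\ln\mathsf p)^2$, where
$\partial_0=\partial/\partial h_0$.

By the $H$-theorem, $Nt\mathcal D$ is at most the mean decrease of
$\int\mathsf p\,(\mathcal H+T\ln\mathsf p)$. We have $|V_x(u)|\le Y_x'+f|u|$
with $\E Y_x'<\infty$. Also
$T\int\mathsf p\ln\mathsf p\ge-f\int\mathsf p\sum_x|h_x|-NT\ln(2T/f)$. Therefore
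\begin{equation}
t\,\mathcal D\le3f\,\E|h_0(t)|+C(f,T).
\label{diss}
\end{equation}

The line may prefer atypical parts of the medium, and we control this as
follows. Let the families $(X_i(a))_{a\in\Z}$, $1\le i\le n$, be independent.
For any random integers $a_i$, with $a_0=0$, and $0<\epsilon<1$,
\begin{equation}
\bE\sum_iX_i(a_i)\le n\ln\Big[\frac{1+\epsilon}{1-\epsilon}
\sup_{i,a}\E e^{X_i(a)}\Big]+\ln\frac1\epsilon\,\sum_i\bE|a_i-a_{i-1}| .
\label{path}
\end{equation}
To see this, bound $\prod_ie^{X_i(a_i)}\epsilon^{|a_i-a_{i-1}|}$ by its sum over
all integer sequences, and use Jensen's inequality. In our applications the
term $\bE|a_1|$ is negligible as $N\to\infty$, because Gronwall's inequality
bounds $\bE h_0^2$ uniformly in $N$.

Taking $X_x(a)=c\sup_{[a,a+1]}\eta_x^2$ and $\epsilon=1/2$ gives
$\bE\eta_0(h_0)^2\le C+C\bE|h_1-h_0|$. It\^o's formula for $h\cdot Ah$ gives
$\bE(Ah)_0^2\le\bE\eta_0(h_0)^2+C$. The symbol of $A$ gives
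$\bE(h_1-h_0)^2\le C\bE(Ah)_0^2$. Together, for large $N$,
\begin{equation}
\bE(Ah)_0^2+\bE(h_1-h_0)^2\le C .
\label{apriori}
\end{equation}

We now redefine $L=\lceil C_6(\ell/f)^{3/2}\rceil$, and put
$W=C_5L^{1/3}\ln L$, $Q=L^{10}$ and $I=B_L$. The kernel is the periodized one.
Measure heights from $z=Q\lfloor h_{L+1}/Q+\vartheta\rfloor$, which depends
only on the exterior of $I$. Averaging over $\vartheta\in[0,1]$ and using
Eq.~(\ref{apriori}), we can fix $\vartheta$ so that $z/Q$ differs between
adjacent translates of $I$ by at most $CL/Q$ on average.

The exterior force $b(x)=\sum_{y\notin I+N\Z}(h_y-z)/(x-y)^2$ is analytic in
the disc $|x|\le L+\frac12$. There $|(x-y)^{-2}-y^{-2}|\le CL^3/|y|^3$. Also
$b(0)=[A_I(h-z)]_0-(Ah)_0$. Thus Eq.~(\ref{apriori}) gives
$\bE\sup|b|\le CL^3Q$. Except with probability $CL^{-7}$, we therefore have
$\sup|b|\le L^{20}$ and $\max_I|h-z|\le2Q$.

Cover $[-L,L]$ by $O(\ln L)$ discs whose doubles lie in the large disc. On each
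one, truncate the Taylor series at order $O(\ln L)$ and round the coefficients.
This produces a deterministic list of at most $e^{C\ln^3L}$ forces. Every such
$b$ has a member $\tilde b$ of the list with $b-1/L\le\tilde b\le b$. Put
$g=G(\tilde b+f)$, so that $|g|\le CL^{21}$.

Call a value of $z$ {\em good} if two conditions hold. First, for every listed
$\tilde b$ and every integer $0\le k\le L^{22}$, the measure with force
$\tilde b+f-kW\kappa$ gives weight at least $1-L^{-30}$ to the tube of radius
$W$ about $g-kW$. Second, $|\eta_x(u)|\le W$ for $x\in I$ and
$|u-z|\le L^{23}$. By Lemma 2 we can fix $C_5$ so that each deterministic $z$
is good with probability at least $1-L^{-10}$. Apply Eq.~(\ref{path}) to
disjoint translates of $I$, with $X_i$ the indicator of not being good and
$\epsilon=L^{-10}$. It shows that the actual $z$ is good except with
probability $CL^{-8}$.

Define a Markov operation $\mathcal K_k$ as follows. If $z$ is not good or
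$\sup|b|>L^{20}$, it does nothing. Otherwise it takes the sites of $I$ with
$h_x-z$ in the window $[g_x-(k+2)W,\,g_x-(k-1)W]$. It resamples them from the
Gibbs measure of $\mathcal H$ restricted to their windows, given all other
heights.

Suppose $h-z\ge g-(k+2)W$ on $I$. The sites of $I$ that are not resampled then
lie above their windows. By monotonicity, the outcome dominates the measure
with force $\tilde b+f-kW\kappa$ restricted to the full window. So afterwards
$h-z\ge g-(k+1)W$, except with weight $L^{-30}$. Apply $\mathcal K_k$ for
$k=L^{22},\dots,1,0$ in turn. At the end $h-z\ge g-W$, except with total
probability $CL^{-7}$.

The bulge of the segment is
\[
Z=h_0-z-(Gb)_0=\sum_{x\in I}G(0,x)(Ah)_x .
\]
At the end of the sweep, $Z\ge cfL-C-W\ge1$ if $C_6$ is large. Before the
sweep, translation invariance gives $\bE Z=0$, and Eq.~(\ref{apriori}) gives
$\bE Z^2\le CL^2$. By the Cauchy--Schwarz inequality,
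$\mathbf P(Z<1)\ge c/L^2$. The sweep must therefore change the law. Since
Markov operations contract the $L^1$ norm,
\begin{equation}
\sum_k\bE\|\mathsf p-\mathsf p\mathcal K_k\|_1\ge c/L^2 .
\label{change}
\end{equation}

It remains to bound each term by the dissipation. The Gibbs measure used by
$\mathcal K_k$ lives on a cube of side $3W$, and it satisfies
\begin{equation}
{\rm Var}\,\psi\le e^{CW^2\ln L/T}\,\langle|\nabla\psi|^2\rangle .
\label{poincare}
\end{equation}
We prove this by canonical paths \cite{js}. Write the variance as half the mean
of $[\psi(h)-\psi(h')]^2$ over two independent samples. Turn $h$ into $h'$ one
coordinate at a time, from the left. Exchanging all coordinates $x<j$ between
the two samples preserves volume and all single-site energies. It changes the
total elastic energy by at most
\[
CW^2\sum_{x<j\le y}(x-y)^{-2}\le CW^2\ln L .
\]
Up to a factor $e^{CW^2\ln L/T}$, the $j$th increment is thus the mean square
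change of $\psi$ when $h_j$ is redrawn from its marginal. The conditional laws
of $h_j$ differ only by forces of size $CW$. So the marginal can be replaced by
the conditional law at a cost $e^{CW^2/T}$. That law is a truncated Gaussian
times $e^{-V_j/T}$, where $V_j$ varies by at most $3W^2$. Its Poincar\'e
constant is at most $CTe^{3W^2/T}$ \cite{hs}. Summing the increments with the
Cauchy--Schwarz inequality proves Eq.~(\ref{poincare}).

On each cube, let $\psi^2$ be the density of the conditional law of $\mathsf p$
with respect to the Gibbs measure. Then
$\langle|\psi^2-1|\rangle^2\le8\,{\rm Var}\,\psi$ and
$2T\nabla\ln\psi=\nabla\mathcal H+T\nabla\ln\mathsf p$. Averaging
Eq.~(\ref{poincare}) over the cubes gives
\[
\big(\bE\|\mathsf p-\mathsf p\mathcal K_k\|_1\big)^2
\le CLT^{-2}e^{CW^2\ln L/T}\,\mathcal D .
\]
Since $W^2\ln L\le C\ell^4/f$, Eq.~(\ref{change}) yields
$\mathcal D\ge e^{-C\ell^4/(Tf)}$ for every $t\ge1$ and all large $N$. With
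Eq.~(\ref{diss}) this is the lower bound in Eq.~(\ref{main}), and the theorem
is proved. $\square$

\medskip
In summary, the creep law of a fracture line follows from its equation of
motion. First, the exponent is exactly $\mu=1$, within the range measured in
paper peeling. Second, the barriers that control the motion scale as $1/f$ up
to logarithms, as the scaling theory assumes. Third, neither rare traps nor
rare weak spots change the exponent, and the velocity is positive at every
small force. Several questions remain. We have not removed the logarithms, and
we do not expect their powers to be optimal. We have not shown that $v_-=v_+$,
nor treated other elastic kernels. Finally, Eq.~(\ref{eom}) lets the front
recede, as the theory behind Eq.~(\ref{creep}) does, whereas peeled paper does
not heal. A strictly irreversible front needs a separate analysis.

\end{document}
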